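\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tg}{\widetilde{g}}

\begin{document}
\title[CR Yamabe invariant and bottom of spectrum]{The CR Yamabe invariant and the bottom of spectrum of K\"ahler--Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The most basic spectral invariant of a complete noncompact Riemannian manifold $(M,g)$ is the bottom of the $L^2$ spectrum of its Laplacian,
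\[
\lambda_0=\inf_{\psi\in C_c^\infty(M)}\frac{\int_M|\nabla\psi|^2}{\int_M\psi^2}.
\]
A lower bound on the Ricci curvature bounds it from above. In real dimension $m$, Cheng \cite{Ch} showed that $\Ric\ge-(m-1)$ forces $\lambda_0\le(m-1)^2/4$. The K\"ahler version was found by P.~Li and J.~Wang \cite{LJ} under a bound on the bisectional curvature, and then by Munteanu \cite{Mu} in the following form.

\begin{theorem}[Munteanu]
A complete noncompact K\"ahler manifold of complex dimension $n$ with $\Ric\ge-(n+1)$ has $\lambda_0\le n^2/2$.
\end{theorem}

The value $n^2/2$ is attained by the complex hyperbolic space $\mathbb{CH}^n$. To know that a manifold attains the extremal value one needs information at infinity. The model result is due to Lee \cite{Lee}; X.~Wang \cite{W} gave a second proof by exhausting the manifold with compact domains.

\begin{theorem}[Lee]
If the conformal infinity of an $m$-dimensional conformally compact Einstein manifold has nonnegative Yamabe invariant, then $\lambda_0=(m-1)^2/4$.
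\end{theorem}

S.-Y.~Li and X.~Wang \cite[Conjecture 1]{LW} conjectured the K\"ahler analogue: an asymptotically complex hyperbolic (ACH) K\"ahler--Einstein manifold whose boundary has nonnegative CR Yamabe invariant satisfies $\lambda_0=n^2/2$. Building on \cite{LT}, they proved a special case.

\begin{theorem}[Li--Wang]\label{LiWang}
Let $\ddb u$ be the Cheng--Yau metric of a smoothly bounded strictly pseudoconvex domain in $\mathbb{C}^n$. If the contact form induced by the defining function $-e^{-u}$ has nonnegative Webster scalar curvature, then $\lambda_0=n^2/2$.
\end{theorem}

The proof applies the maximum principle to the gradient of the K\"ahler potential. It therefore needs a global potential, and a pointwise sign for the curvature of the contact form which that potential induces. The later results known to us have similar restrictions. This is so for the super-pseudoconvex domains of \cite{Li} and for F.~Wang's work on scattering operators \cite{FW}, while the lower bounds in \cite{CCL,CJ} use a global potential or a bounded primitive of the K\"ahler form. See \cite{CC} for a recent survey.

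In this paper we prove the conjecture in all dimensions $n\ge2$.

\begin{theorem}\label{main}
Let $(M,g)$ be an ACH K\"ahler--Einstein manifold of complex dimension $n\geq 2$ with boundary $\Sigma$. If the CR Yamabe invariant $Y(\Sigma)$ is nonnegative, then $\lambda_0=n^2/2$, and the spectrum is $[n^2/2,\infty)$.
\end{theorem}

It follows from a sharp inequality, which needs only a lower bound on the Ricci curvature. Put
\[
S(g)=\inf_{\psi\in C_c^\infty(M)}\frac{\int_M\big(|\nabla\psi|^2-\frac{n^2}{2}\psi^2\big)}{\big(\int_M|\psi|^{2+2/n}\big)^{n/(n+1)}} .
\]
In Section 2 we attach to an ACH metric a number $Y(g)$, which equals $Y(\Sigma)$ when $g$ is Einstein. We write $Y_0$ for the CR Yamabe invariant of the sphere $S^{2n-1}$.

\begin{theorem}\label{sob}
Let $(M,g)$ be an ACH K\"ahler manifold of complex dimension $n\ge2$ with $\Ric\ge-(n+1)$ and $Y(g)\ge0$. Then
\begin{equation}\label{sharp}
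S(g)\ge\frac n2\left(\frac{Y(g)}{n-1}\right)^{n/(n+1)} .
\end{equation}
Equality holds for $\mathbb{CH}^n$. The inequality is strict whenever $Y(g)<Y_0$; in particular $S(g)>0$ even when $Y(g)=0$.
\end{theorem}

We replace the maximum principle by a divergence identity, applied to the minimizer of a Robin problem on a large compact domain. The boundary term turns out to be, asymptotically, the CR Yamabe functional, so that no preferred contact form is needed.

Several ideas come from earlier work. Inequalities between the Yamabe invariants of a Poincar\'e--Einstein manifold and of its boundary were derived from Obata-type identities by Gursky--Han \cite{GH}, Chen--Lai--Wang \cite{CLW} and Wang--Wang \cite{WW}; see also Wu \cite{Wu}. Integration by parts on the complex Hessian is the key to \cite{Mu}, and weighted combinations of the two K\"ahler Bochner formulas are used on closed manifolds in \cite{BM,CWW}. On $\mathbb{CH}^n$ itself, \eqref{sharp} is the Jerison--Lee inequality \cite{JL2} on $S^{2n+1}$ for functions invariant under rotation of the last coordinate.

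Section 2 relates the second fundamental form of large hypersurfaces to the Webster curvature. Section 3 proves the identity, and a version of Theorem \ref{sob} for compact manifolds with boundary. Section 4 proves Theorems \ref{main} and \ref{sob}. In Section 5 we turn to the Cheng--Yau metric, and deduce that some strictly convex domains have boundaries of negative CR Yamabe invariant.

\section{The geometry near infinity}

Let $M$ be a connected precompact domain in a complex manifold of complex dimension $n\ge2$, with smooth strictly pseudoconvex boundary $\Sigma$. Fix a defining function $\phi\in C^\infty(\overline M)$ which is negative in $M$ and strictly plurisubharmonic near $\Sigma$, and put
\[
\rho=-\phi,\qquad r=-\log\rho,\qquad\omega_0=\ddb r .
\]
Near $\Sigma$ the form $\omega_0$ defines a K\"ahler metric $\widehat g$ of bounded geometry \cite[Section 1]{CY}. We denote its connection by $\widehat\nabla$.

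\begin{definition}\label{ach}
A smooth K\"ahler metric $g$ on $M$, with K\"ahler form $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$, is ACH if near $\Sigma$
\[
\omega=\omega_0+\Theta+\Xi ,
\]
where $\Theta,\Xi$ are real $(1,1)$-forms, $\Theta$ is $C^3$ up to $\Sigma$, and $|\widehat\nabla^k\Xi|_{\widehat g}=o(\rho)$ for $k=0,1,2$.
\end{definition}

The definition in \cite{LW} is the case $\Xi=0$. We allow $\Xi$ in order to include the logarithmic terms of the Cheng--Yau metric.

The contact form $\theta=\sqrt{-1}\,\overline\partial\phi|_\Sigma$ has Levi metric $G_\theta=d\theta(\cdot,J\cdot)$, horizontal gradient $\nabla_b$ and volume form $dv_\theta=\theta\wedge(d\theta)^{n-1}/(n-1)!$. Its Webster scalar curvature $\mathcal R_\theta$ is normalized to be $n(n-1)$ when $\phi=|z|^2-1$. We shall see that
\[
\sigma=\lim_{\rho\to0}\rho^{-1}\left(\tfrac12\mathrm{Scal}_g+n(n+1)\right)
\]
exists as a continuous function on $\Sigma$. Define
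\[
\mathcal Y(f)=\frac{\int_\Sigma\big(\frac{2n}{n-1}|\nabla_bf|^2+(\mathcal R_\theta-\sigma)f^2\big)dv_\theta}{\big(\int_\Sigma|f|^{2n/(n-1)}dv_\theta\big)^{(n-1)/n}},\qquad Y(g)=\inf_f\mathcal Y(f).
\]
Replacing $\phi$ by $e^k\phi$ changes $\theta$ to $e^k\theta$ and $\sigma$ to $e^{-k}\sigma$, so $Y(g)$ does not depend on $\phi$. If $g$ is Einstein, then $\Ric=-(n+1)g$ and $\sigma=0$, so $Y(g)$ is the CR Yamabe invariant $Y(\Sigma)$ of \cite{JL1}. By \cite{JL2},
\begin{equation}\label{Y0}
Y_0=n(n-1)\left(\frac{(2\pi)^n}{(n-1)!}\right)^{1/n},
\end{equation}
and $Y_0$ is also the infimum of the Yamabe quotient over compactly supported functions on the Heisenberg group of dimension $2n-1$.

\medskip
\noindent\textbf{Convention.} Through the end of Section 4, norms, gradients, Laplacians and measures on $M$ refer to $\tg=2g$ unless stated otherwise. Thus
\[
\Delta f=g^{i\bar j}f_{i\bar j},\qquad|\nabla f|^2=g^{i\bar j}f_if_{\bar j},
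\]
the curvature hypothesis reads $\Ric\ge-\frac{n+1}2\tg$, and the extremal value of $\lambda_0$ is $n^2/4$. We identify vectors with covectors. A symmetric $2$-tensor is written $A=A^++A^-$, where $A^\pm(J\cdot,J\cdot)=\pm A^\pm$.

\medskip
On the boundary of a domain, let $\nu$ be the outer unit normal, $\xi=J\nu$, $\Pi=\langle\nabla_\cdot\nu,\cdot\rangle$ and $H=\tr\Pi$. We measure the deviation from a horosphere of $\mathbb{CH}^n$ by the tensor $\beta$ on the boundary and the function $\mathcal K$ given by
\begin{equation}\label{beta}
\beta=\Pi-\tfrac12(\tg+\xi\otimes\xi),\qquad
\mathcal K=nH-\Pi(\xi,\xi)-(n^2-1).
\end{equation}
Let $M_\eps=\{\rho\ge\eps\}$ and $\Sigma_\eps=\partial M_\eps$. Functions on $\Sigma$ are extended continuously to a collar.

\begin{proposition}\label{asym}
For an ACH metric the limit $\sigma$ exists, and uniformly on $\Sigma_\eps$
\[
\beta=O(\eps),\qquad 2\mathcal K=\eps(\mathcal R_\theta-\sigma)+o(\eps).
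\]
\end{proposition}

\begin{proof}
Work in holomorphic coordinates near a point of $\Sigma$, and raise the indices of $\phi_i$ with the inverse $[\phi^{i\bar j}]$ of $[\phi_{i\bar j}]$. The quantities
\[
\kappa=(\phi^i\phi_i+\rho)^{-1},\qquad a^{i\bar j}=\phi^{i\bar j}-\kappa\phi^i\phi^{\bar j},\qquad\mathcal J=\kappa^{-1}\det[\phi_{i\bar j}]
\]
are smooth up to $\Sigma$. From $\widehat g_{i\bar j}=\phi_{i\bar j}/\rho+\phi_i\phi_{\bar j}/\rho^2$ we get
\[
\widehat g^{i\bar j}=\rho a^{i\bar j},\qquad
\widehat g^{i\bar j}r_{\bar j}=\rho\kappa\phi^i,\qquad
\widehat g^{i\bar j}r_ir_{\bar j}=1-\rho\kappa,\qquad
\det[\widehat g_{i\bar j}]=\rho^{-n-1}\mathcal J,
\]
and
\begin{gather*}
\widehat\Gamma_{ik}^m=r_i\delta_k^m+r_k\delta_i^m+a^{m\bar l}\phi_{ik\bar l}+\kappa\phi^m\phi_{ik},\\
\widehat\nabla_i\widehat\nabla_kr=-r_ir_k+\kappa(\phi_{ik}-\phi^{\bar l}\phi_{ik\bar l}).
\end{gather*}
Since $|dz^i|=O(\rho^{1/2})$ and $|dr|=O(1)$, these formulas show that a covariant $2$-tensor which is $C^2$ up to $\Sigma$ is $O(\rho)$ together with two covariant derivatives. Hence so is $h=\Theta+\Xi$, and $\nabla-\widehat\nabla=O(\rho)$.

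Put $A=\nabla^2r$ and $\tau=a^{i\bar j}\Theta_{i\bar j}$. From $r_{i\bar j}=g_{i\bar j}-h_{i\bar j}$ and the formula for $\widehat\nabla_i\widehat\nabla_kr$,
\begin{equation}\label{hessr}
A=\tfrac12(\tg-\nabla r\otimes\nabla r+J\nabla r\otimes J\nabla r)+O(\rho),\qquad\Delta r=n-\rho\tau+o(\rho).
\end{equation}
The value of $\Theta$ on the vector $\widehat g^{i\bar j}r_{\bar j}\partial_i$ and its conjugate is $\rho^2$ times a function which is $C^3$ up to $\Sigma$. Therefore
\[
A(\nu,\nu)+A(\xi,\xi)=1+o(\rho),\qquad|\nabla r|^2=1-\rho\kappa+o(\rho),
\]
and the last remainder also has gradient $o(\rho)$. It follows that
\[
A(\nu,\nu)=\frac{\langle\nabla|\nabla r|^2,\nabla r\rangle}{2|\nabla r|^2}=\tfrac12\rho\kappa+o(\rho).
\]
As $\Pi$ is the restriction of $A/|\nabla r|$, we obtain $\beta=O(\rho)$ and
\[
\Pi(\xi,\xi)=1+o(\rho),\qquad H=n+\rho\left(\tfrac{n-1}2\kappa-\tau\right)+o(\rho).
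\]
Thus
\begin{equation}\label{K}
2\mathcal K=\rho\big(n(n-1)\kappa-2n\tau\big)+o(\rho).
\end{equation}

Next, $\frac12\mathrm{Scal}_g=-\Delta\log\det[g_{i\bar j}]$ and
\[
\log\det[g_{i\bar j}]=(n+1)r+\log\mathcal J+\rho\tau+o(\rho),
\]
where the remainder is $o(\rho)$ with two covariant derivatives. If $f$ is $C^2$ up to $\Sigma$, then $\Delta f=\rho a^{i\bar j}f_{i\bar j}+O(\rho^2)$. On $\Sigma$ we have $a^{i\bar j}\phi_{\bar j}=0$ and $a^{i\bar j}\phi_{i\bar j}=n-1$, so $\Delta(\rho\tau)=-(n-1)\rho\tau+o(\rho)$. With \eqref{hessr}, this shows that $\sigma$ exists and
\[
\sigma=2n\tau-a^{i\bar j}(\log\mathcal J)_{i\bar j}.
\]
Finally, $\mathcal J$ is the Fefferman determinant of $\phi$, and the trace of the Li--Luk formula for the Webster Ricci tensor \cite{LL} is
\[
\mathcal R_\theta=n(n-1)\kappa-a^{i\bar j}(\log\mathcal J)_{i\bar j}\quad\text{on }\Sigma .
\]
Hence $\mathcal R_\theta-\sigma=n(n-1)\kappa-2n\tau$, and \eqref{K} finishes the proof.
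\end{proof}

\section{Compact manifolds with boundary}

Let $(N,\tg)$ be a compact connected K\"ahler manifold of complex dimension $n\ge2$ with nonempty smooth boundary. Decompose a vector $Z$ tangent to $\partial N$ as $Z=Z_b+z\xi$ with $Z_b\perp\xi$. With the notation \eqref{beta}, put
\begin{equation}\label{q}
\begin{split}
q(Z)={}&2\mathcal K+n(n-1)|Z_b|^2+(n^2-1)z^2-4\beta(\xi,JZ_b)\\
&+2n\beta(Z,Z)-2\beta(JZ_b,JZ_b)+2(\tr\beta)z^2-4z\beta(Z,\xi).
\end{split}
\end{equation}
For $u\in C^\infty(\partial N)$ let
\[
\mathcal B(u)=\int_{\partial N}e^{-(n-1)u}q(\nabla^{\partial N}u),\qquad v(u)=\int_{\partial N}e^{-nu},
\]
and let $y(N)=\inf_u\mathcal B(u)/v(u)^{(n-1)/n}$. In the interior we consider
\[
\mathcal F(\psi)=\int_N\Big(|\nabla\psi|^2-\frac{n^2}4\psi^2\Big)+\frac n2\int_{\partial N}\psi^2,\qquad
\mathcal S(N)=\inf_{\psi\in H^1(N)}\frac{\mathcal F(\psi)}{\|\psi\|^2_{2+2/n}} .
\]

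\begin{theorem}\label{cpt}
Assume that $\Ric\ge-\frac{n+1}2\tg$ and $y(N)\ge0$. Then $\mathcal S(N)>0$ and
\[
\mathcal S(N)\ge\frac n4\left(\frac{y(N)}{n-1}\right)^{n/(n+1)}.
\]
In particular the first Dirichlet eigenvalue of $N$ exceeds $n^2/4$.
\end{theorem}

This is a counterpart of \cite[Theorem 5]{LW}, with the Ricci curvature in place of the bisectional curvature and with a different boundary condition.

The proof rests on two lemmas. For $u\in C^\infty(N)$ write $U=\nabla u$, $A=\nabla^2u$, and
\begin{gather*}
E=A^+-\frac{\Delta u}{2n}\tg,\qquad D=A^-+\tfrac12(U\otimes U-JU\otimes JU),\qquad w=\Delta u-n|U|^2,\\
F=2n\big(\nabla_UU-(\Delta u)U\big)-2\nabla_{JU}JU+(n^2-1)(1+|U|^2)U .
\end{gather*}

\begin{lemma}\label{div}
For every smooth function $u$,
\begin{align*}
e^{(n-1)u}\dv\big(e^{-(n-1)u}F\big)={}&2(n+1)|E|^2+2(n-1)|D|^2\\
&+2(n-1)\Big(\Ric(U,U)+\frac{n+1}2|U|^2\Big)\\
&+\frac{n-1}n\,w\,\big(n(n+1)+n^2|U|^2-(2n+1)\Delta u\big).
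\end{align*}
\end{lemma}

\begin{proof}
Write $\ell=\Delta u$ and $Q=|U|^2$. We apply the Bochner formula
\[
\dv\big(\nabla_XX-(\dv X)X\big)=\tr(\nabla X\circ\nabla X)-(\dv X)^2+\Ric(X,X)
\]
to $X=U$ and to $X=JU$. Since $\nabla(JU)=JA$, we have $\dv JU=0$ and $\tr(JAJA)=|A^-|^2-|A^+|^2$. Hence
\begin{align*}
\dv F={}&2(n+1)|A^+|^2+2(n-1)|A^-|^2+2(n-1)\Ric(U,U)\\
&-2n\ell^2+(n^2-1)\big((1+Q)\ell+2A(U,U)\big).
\end{align*}
Also $\langle\nabla_{JU}JU,U\rangle=-A(JU,JU)$, so
\[
\langle F,U\rangle=2n\big(A(U,U)-\ell Q\big)+2A(JU,JU)+(n^2-1)(1+Q)Q .
\]
In $\dv F-(n-1)\langle F,U\rangle$ the terms with $A(U,U)$ and $A(JU,JU)$ add up to $2(n-1)\big(A(U,U)-A(JU,JU)\big)$. They are absorbed by means of
\[
|D|^2=|A^-|^2+A(U,U)-A(JU,JU)+\tfrac12Q^2 .
\]
We also have $|A^+|^2=|E|^2+\ell^2/(2n)$. After the first three terms of the asserted formula are removed, there remains
\[
(n-1)\Big(-\frac{2n+1}n\ell^2+(3n+1)\ell Q+(n+1)\ell-n^2Q^2-n(n+1)Q\Big),
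\]
which equals $\frac{n-1}n(\ell-nQ)\big(n(n+1)+n^2Q-(2n+1)\ell\big)$.
\end{proof}

\begin{lemma}\label{flux}
If $\partial_\nu u=1$ on $\partial N$, then $\int_{\partial N}e^{-(n-1)u}\langle F,\nu\rangle=-\mathcal B(u)$.
\end{lemma}

\begin{proof}
Let $Z=\nabla^{\partial N}u=Z_b+z\xi$ and $W=\xi+JZ_b$. Along the boundary $U=Z+\nu$ and $JU=W-z\nu$. For any vector field $X$, equal to $X^\top+x\nu$ along the boundary,
\[
\langle\nabla_XX-(\dv X)X,\nu\rangle=X^\top(x)-\Pi(X^\top,X^\top)-x\dv_{\partial N}X^\top-Hx^2 .
\]
Write $\simeq$ for equality of the integrals over $\partial N$ against $e^{-(n-1)u}$. Taking $X=U$ and integrating by parts gives
\[
\langle\nabla_UU-(\Delta u)U,\nu\rangle\simeq-H-\Pi(Z,Z)-(n-1)|Z|^2 .
\]
Now take $X=JU$. Differentiating $\partial_\nu u=1$ along $\xi$ gives $A(\xi,\nu)=-\Pi(Z,\xi)$, so
\[
0=\dv JU=\dv_{\partial N}W-Hz+\langle JA\nu,\nu\rangle=\dv_{\partial N}W-Hz+\Pi(Z,\xi).
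\]
Since $W(u)=z$, we have $-W(z)\simeq z\dv_{\partial N}W-(n-1)z^2$. Therefore
\[
\langle\nabla_{JU}JU,\nu\rangle\simeq(H-n+1)z^2-2z\Pi(Z,\xi)-\Pi(W,W).
\]
Altogether,
\begin{align*}
-\langle F,\nu\rangle\simeq{}&2n\big(H+\Pi(Z,Z)+(n-1)|Z|^2\big)-(n^2-1)(2+|Z|^2)\\
&+2\big((H-n+1)z^2-2z\Pi(Z,\xi)-\Pi(W,W)\big).
\end{align*}
Substituting $\Pi=\frac12(\tg+\xi\otimes\xi)+\beta$ and $H=n+\tr\beta$ turns the right side into $q(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cpt}]
The exponent $2+2/n$ is below the Sobolev exponent $2n/(n-1)$. Hence $\mathcal S(N)$ is attained by some $\psi\ge0$ with $\|\psi\|_{2+2/n}=1$. By elliptic regularity, the strong maximum principle and the Hopf lemma, $\psi$ is smooth and positive on $N$, boundary included. Writing $\mathcal S(N)=n^2\mu/4$, we have
\begin{equation}\label{EL}
-\Delta\psi=\frac{n^2}4\big(\psi+\mu\psi^{1+2/n}\big),\qquad\partial_\nu\psi=-\frac n2\psi .
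\end{equation}
Define $u$ by $\psi=e^{-nu/2}$. Then
\begin{equation}\label{ueq}
\Delta u=\frac n2\big(1+|U|^2+\mu e^{-u}\big),\qquad\partial_\nu u=1,\qquad\int_Ne^{-(n+1)u}=1 .
\end{equation}
Thus $w=\frac n2(1-|U|^2+\mu e^{-u})$, and
\[
n(n+1)+n^2|U|^2-(2n+1)\Delta u=w-n(n+1)\mu e^{-u}.
\]
Since $\dv(e^{-nu}U)=e^{-nu}w$, the number $v=v(u)>0$ equals $\int_Ne^{-nu}w$. Put
\[
\mathcal D=\int_Ne^{-(n-1)u}\big(2(n+1)|E|^2+2(n-1)|D|^2\big),\qquad\mathcal E=\int_Ne^{-(n-1)u}w^2 .
\]
The normalization in \eqref{ueq} gives
\begin{equation}\label{CS}
\mathcal E-v^2=\int_Ne^{-(n-1)u}(w-ve^{-u})^2\ge0 .
\end{equation}
Integrating Lemma \ref{div}, and using Lemma \ref{flux} and the Ricci bound, we arrive at
\begin{equation}\label{key}
\mathcal B(u)+\mathcal D+\frac{n-1}n\mathcal E\le(n^2-1)\mu v .
\end{equation}
So far the sign of $y(N)$ has not been used.

If $y(N)\ge0$, the left side of \eqref{key} is positive, so $\mu>0$. Dividing by $v^{(n-1)/n}$,
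\begin{equation}\label{key2}
y(N)\le\frac{\mathcal B(u)}{v^{(n-1)/n}}\le\Phi_\mu(v)-\frac{\mathcal D+\frac{n-1}n(\mathcal E-v^2)}{v^{(n-1)/n}},
\end{equation}
where $\Phi_\mu(t)=\frac{n-1}n\,t^{1/n}\big(n(n+1)\mu-t\big)$. On $[0,\infty)$ the function $\Phi_\mu$ has its only maximum at $t=n\mu$, with value $(n-1)(n\mu)^{(n+1)/n}$. Hence $n\mu\ge(y(N)/(n-1))^{n/(n+1)}$, as claimed.
\end{proof}

\section{Passing to the limit}

Let $(M,g)$ be ACH with $\Ric\ge-(n+1)g$, and write $Y=Y(g)$. We apply the construction of Section 3 to $N=M_\eps$, and mark the resulting objects with a subscript $\eps$. Every $\psi\in C_c^\infty(M)$ is a competitor for $\mathcal S(M_\eps)$ when $\eps$ is small. Taking the rescaling into account, we get
\begin{equation}\label{limsup}
2^{-1/(n+1)}S(g)\ge\limsup_{\eps\to0}\mathcal S(M_\eps)=\frac{n^2}4\limsup_{\eps\to0}\mu_\eps .
\end{equation}
By Gray's stability theorem we may identify $\Sigma_\eps$ with $\Sigma$ by diffeomorphisms which depend smoothly on $\eps\ge0$, start at the identity, and preserve the contact distributions.

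\begin{lemma}\label{yam}
There are numbers $\delta_\eps\to0$ such that for all $u\in C^\infty(\Sigma_\eps)$
\[
\frac{\mathcal B(u)}{v(u)^{(n-1)/n}}\ge(2-\delta_\eps)\,\mathcal Y\big(e^{-(n-1)u/2}\big)-\delta_\eps .
\]
In particular $\liminf_{\eps\to0}y(M_\eps)\ge2Y$.
\end{lemma}

\begin{proof}
By Proposition \ref{asym}, the linear term in \eqref{q} is at most $\eps^{1/2}|Z_b|^2+C\eps^{3/2}$ in absolute value, and the terms in the second line of \eqref{q} are $O(\eps)|Z|^2$. Hence, uniformly in $Z$,
\[
q(Z)\ge(1-o(1))\,n(n-1)|Z_b|^2+\eps\big(\mathcal R_\theta-\sigma-o(1)\big).
\]
Up to factors $1+o(1)$, the metric $\tg$ on the contact distribution of $\Sigma_\eps$ is $(2/\eps)G_\theta$, and the area element is $(2/\eps)^ndv_\theta$. For $f=e^{-(n-1)u/2}$ and $Z=\nabla^{\Sigma_\eps}u$ this gives
\[
n(n-1)f^2|Z_b|^2=(1+o(1))\,\eps\,\frac{2n}{n-1}|\nabla_bf|^2 .
\]
Moreover $e^{-nu}=f^{2n/(n-1)}$, and the powers of $\eps$ in the quotient combine to $\eps(2/\eps)^n(2/\eps)^{1-n}=2$. The errors of order zero are controlled by H\"older's inequality on $\Sigma$.
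\end{proof}

When $Y=0$, the numbers $y(M_\eps)$ may be slightly negative. The next lemma provides the necessary room.

\begin{lemma}\label{gap}
There is $c_0>0$ such that $\mathcal E_\eps\ge c_0$ for all small $\eps$.
\end{lemma}

\begin{proof}
Constants in this proof are independent of $\eps$. We first show that for $f\in H^1(M_\eps)$
\begin{equation}\label{unif}
\|f\|_2^2+\|f\|_{2n/(n-1)}^2\le C\Big(\int_{M_\eps}|\nabla f|^2+\int_{\Sigma_\eps}f^2\Big).
\end{equation}
By \eqref{hessr}, $\Delta r\ge1$ outside a compact set $K$. As $M$ has infinite volume, there is $\eta\in C_c^\infty(M)$ with $\int\eta=0$, $\eta\ge-1/2$ everywhere, and $\eta\ge1-\Delta r$ on $K$. As $M$ is connected, $\eta=\dv X_0$ for a compactly supported vector field $X_0$. The field $X=\nabla r+X_0$ is bounded, satisfies $1/2\le\dv X\le C$, and has $\langle X,\nu\rangle\to1$ on $\Sigma_\eps$. The divergence theorem for $|f|X$ gives
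\begin{equation}\label{trace}
\int_{\Sigma_\eps}|f|\le C\int_{M_\eps}(|\nabla f|+|f|),\qquad
\int_{M_\eps}|f|\le C\int_{M_\eps}|\nabla f|+C\int_{\Sigma_\eps}|f| .
\end{equation}
The metric is quasi-isometric to one of bounded geometry, so $W^{1,1}(M)$ embeds in $L^{2n/(2n-1)}(M)$ \cite[Theorem 2.21]{Au}. Apply this embedding to the extension of $f$ by zero, whose jump contributes $\int_{\Sigma_\eps}|f|$. With the first inequality in \eqref{trace} we get $\|f\|_{2n/(2n-1)}\le C\|f\|_{W^{1,1}(M_\eps)}$. Replacing $f$ by $|f|^{(2n-1)/(n-1)}$ yields $\|f\|_{2n/(n-1)}\le C\|f\|_{H^1(M_\eps)}$. The second inequality in \eqref{trace}, applied to $f^2$, now gives \eqref{unif}.

Take $f=e^{-nu_\eps}$. Then $\Delta f=-nfw_\eps$, $\partial_\nu f=-nf$ and $\int f^{(n+1)/n}=1$. By the Cauchy--Schwarz inequality, $L=\|\Delta f\|_1\le n\mathcal E_\eps^{1/2}$. For $t>0$ and $f_t=\min(f,t)$,
\[
\int_{M_\eps}|\nabla f_t|^2+n\int_{\Sigma_\eps}ff_t=-\int_{M_\eps}f_t\Delta f\le tL .
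\]
By \eqref{unif}, the volume of $\{f>t\}$ is at most $C\min\{L/t,(L/t)^{n/(n-1)}\}$. Since $1<\frac{n+1}n<\frac n{n-1}$, integration in $t$ gives $1=\int f^{(n+1)/n}\le CL^{(n+1)/n}$. So $L$, and hence $\mathcal E_\eps$, is bounded below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sob}]
\emph{The inequality.} If $Y>0$, then \eqref{sharp} follows from Theorem \ref{cpt}, Lemma \ref{yam} and \eqref{limsup}. For $Y=0$, let $\mu_\eps^+=\max(\mu_\eps,0)$ and $y_\eps^-=\max(-y(M_\eps),0)$. Divide \eqref{key} by $\mathcal E_\eps$, and use $v_\eps\le\mathcal E_\eps^{1/2}$ and Lemma \ref{gap}. This gives
\begin{equation}\label{room}
\frac{n-1}n\le(n^2-1)\,c_0^{-1/2}\mu_\eps^++c_0^{-(n+1)/(2n)}y_\eps^- .
\end{equation}
By Lemma \ref{yam}, $y_\eps^-\to0$. Hence $\liminf\mu_\eps>0$, and $S(g)>0$.

\smallskip
\emph{The ball.} In this paragraph we use $g$ rather than $\tg$. On $\mathbb{CH}^n$, with $\rho=1-|z|^2$, the function $\psi=\rho^{n/2}$ satisfies
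\[
-\Delta_g\psi-\frac{n^2}2\psi=\frac{n^2}2\psi^{1+2/n},\qquad\int\psi^{2+2/n}dV_g=\frac{(2\pi)^n}{n!}.
\]
Cut it off with $\chi_L=\chi(r/L)$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The error $\int\psi^2|\nabla\chi_L|^2$ is $O(1/L)$. Therefore $S(g)\le\frac{n^2}2((2\pi)^n/n!)^{1/(n+1)}$. By \eqref{Y0}, this number is the right side of \eqref{sharp}.

\smallskip
\emph{Strictness.} The case $Y=0$ has been treated. Suppose that $Y>0$ and equality holds in \eqref{sharp}. We show that $Y\ge Y_0$.

By \eqref{limsup}, Theorem \ref{cpt} and Lemma \ref{yam}, $\mu_\eps$ converges to the number $\mu>0$ with $\max\Phi_\mu=2Y$. Then \eqref{key2} forces
\begin{equation}\label{defect}
v_\eps\to n\mu,\qquad\mathcal D_\eps\to0,\qquad\mathcal E_\eps-v_\eps^2\to0,\qquad\mathcal B(u_\eps)/v_\eps^{(n-1)/n}\to2Y .
\end{equation}
The potential $\psi_\eps^{2/n}$ in \eqref{EL} is bounded in $L^{n+1}$, and $n+1$ exceeds half the real dimension. By the Harnack inequality and elliptic estimates, a subsequence of $\psi_\eps$ converges in $C^2_{\rm loc}(M)$ to a function $\psi$ which is either positive or identically zero.

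\smallskip
\emph{Case 1: $\psi=e^{-nu/2}>0$.} By \eqref{defect} and \eqref{CS}, $u$ satisfies $E=D=0$ and $w=n\mu e^{-u}$. Together with the equation in \eqref{ueq}, this gives
\[
|U|^2=1-\mu e^{-u},\qquad\nabla^2u=\tfrac12(\tg-U\otimes U+JU\otimes JU).
\]
The function $u$ is Lipschitz, $e^{-(n+1)u}$ is integrable, and unit balls have volume bounded below. So $u\to\infty$ at infinity, and $u$ attains its minimum $\log\mu$ at some point $o$. Along any unit speed geodesic from $o$ we have $u''\ge\frac12(1-u'^2)$ and $u'\le(1-\mu e^{-u})^{1/2}$. These bound $u$ from below and from above by the same function, so $u=\log\mu+2\log\cosh(t/2)$ at time $t$. Thus all geodesics from $o$ minimize, and $\exp_o$ is a diffeomorphism. The Hessian of the distance $t$ from $o$ has eigenvalue $\coth t$ on $J\nabla t$, and $\frac12\coth(t/2)$ on $\{\nabla t,J\nabla t\}^\perp$. This splitting is parallel along radial geodesics, so the radial Jacobi fields are those of the complex hyperbolic space. Hence $(M,g)$ is isometric to $\mathbb{CH}^n$. The value of $S$ found above and equality in \eqref{sharp} give $Y=Y_0$.

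\smallskip
\emph{Case 2: $\psi=0$.} Passing to a subsequence, the probability measures $\psi_\eps^{2+2/n}dV$ converge weakly on $\overline M$ to a probability measure $m$ supported on $\Sigma$. Since $\rho\in L^{n+1}(M)$ and $\psi_\eps\to0$ locally, H\"older's inequality gives $\int\rho\psi_\eps^2\to0$. Every $\chi\in C^\infty(\overline M)$ satisfies $|\nabla\chi|^2+|\Delta\chi|=O(\rho)$. By \eqref{EL},
\[
\mathcal S(M_\eps)\|\chi\psi_\eps\|_{2+2/n}^2\le\mathcal F(\chi\psi_\eps)=\mathcal S(M_\eps)\int\chi^2\psi_\eps^{2+2/n}+\int\psi_\eps^2|\nabla\chi|^2 .
\]
In the limit, $\|\chi\|_{L^{2+2/n}(m)}\le\|\chi\|_{L^2(m)}$. So every $|\chi|$ is constant $m$-almost everywhere, and $m$ is the Dirac mass at a point $p\in\Sigma$. Green's formula for $\chi$ and $\psi_\eps^2=e^{-nu_\eps}$, together with \eqref{CS} and \eqref{defect}, gives
\[
\int_{\Sigma_\eps}\chi e^{-nu_\eps}=\int_{M_\eps}\chi e^{-nu_\eps}w_\eps+o(1)=v_\eps\chi(p)+o(1).
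\]
Let $f_\eps$ be the multiple of $e^{-(n-1)u_\eps/2}|_{\Sigma_\eps}$ with unit norm in $L^{2n/(n-1)}(\Sigma,dv_\theta)$. We have shown that $f_\eps^{2n/(n-1)}dv_\theta$ converges to the Dirac mass at $p$; consequently $f_\eps\to0$ in $L^2$. By Lemma \ref{yam} and \eqref{defect}, $\mathcal Y(f_\eps)\to Y$.

Choose Darboux coordinates at $p$ in which $\theta$ is the Heisenberg contact form and $G_\theta$ agrees with the Heisenberg Levi metric at $p$. Given $\delta>0$, the sharp Heisenberg inequality yields
\[
\frac{2n}{n-1}\int_\Sigma|\nabla_bf|^2dv_\theta\ge(1-\delta)Y_0\|f\|^2_{2n/(n-1)}
\]
for all $f$ supported close enough to $p$. Apply this to $f_\eps$ times a cutoff function equal to $1$ near $p$. As $f_\eps\to0$ in $L^2$, we get $Y\ge(1-\delta)Y_0$. Hence $Y\ge Y_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Here $Y(g)=Y(\Sigma)\ge0$, so Theorem \ref{sob} gives $\lambda_0(g)\ge n^2/2$. Conversely, let $s=n/2+\sqrt{-1}\,t$ with $t$ real. By \eqref{hessr} and $|\nabla r|^2=1+O(\rho)$,
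\[
-\Delta e^{-sr}=\big(n^2/4+t^2+O(\rho)\big)e^{-sr}.
\]
The volume element is comparable to $e^{nr}dr\,dv_\theta$. So for a nonzero $\chi\in C_c^\infty(1,2)$, the functions $\chi(r/L)e^{-sr}$ form, after normalization, a Weyl sequence as $L\to\infty$. Thus the spectrum of $\tg$ contains $[n^2/4,\infty)$, and that of $g$ is $[n^2/2,\infty)$.
\end{proof}

\begin{remark}
By \eqref{room}, $S(g)>0$ and $\lambda_0=n^2/2$ still hold when $Y(g)>-\delta$, where $\delta>0$ depends only on $n$ and the constant in \eqref{unif}.
\end{remark}

\begin{remark}
The term $\sigma$ cannot be dropped from the definition of $Y(g)$. Consider $\omega=\ddb f(t)$ on the unit ball, where $t=\log|z|^2$. Write $x=f'$ and $f''=\Lambda(x)$. Then $\Ric+(n+1)\omega=\ddb k(t)$, where
\[
k'=\eta(x):=n+(n+1)x-x^{1-n}\frac{d}{dx}\big(x^{n-1}\Lambda\big).
\]
Choose a smooth nondecreasing $\eta\le(n+1)x$, equal to $(n+1)x$ on $[0,L]$ and constant for large $x$. Solve for $\Lambda$ with $\Lambda=x$ on $[0,L]$, and set $t=-\int_x^\infty dx/\Lambda$. For large $x$ we have $\Lambda=x^2+c_1x+c_2x^{1-n}$, so $f+\log(-t)$ is smooth at $t=0$. The metric is therefore ACH, has $\Ric\ge-(n+1)$, and has the standard sphere as its boundary. It contains a flat ball of radius $\sqrt{2L}$, so $\lambda_0\le C_n/L$.
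\end{remark}

\begin{remark}
One always has $Y(g)\le Y(\Sigma)\le Y_0$, and $Y(\Sigma)<Y_0$ if $n\ge3$ and $\Sigma$ is not locally spherical \cite{JL1,JL3}. We have not classified the manifolds with $Y(g)=Y_0$. We also do not know whether $Y(g)\geq0$ determines the Cheeger constant, as the Yamabe condition does in the Riemannian case \cite{W}.
\end{remark}

\section{Strictly pseudoconvex domains in $\mathbb{C}^n$}

We return to the normalization $\Ric=-(n+1)g$. Let $\Omega\subset\mathbb C^n$, $n\ge2$, be a smoothly bounded strictly pseudoconvex domain. Its Cheng--Yau metric \cite{CY} is $\ddb u$, where $\det[u_{i\bar j}]=e^{(n+1)u}$ and $u=\infty$ on $\partial\Omega$. Lee and Melrose \cite{LM} proved that there is an asymptotic expansion
\[
e^{-u}\sim\rho\sum_{k\ge0}\eta_k(\rho^{n+1}\log\rho)^k,\qquad\eta_k\in C^\infty(\overline\Omega),\quad\eta_0>0,
\]
which may be differentiated. So Definition \ref{ach} holds with $\Theta=-\ddb\log\eta_0$, and with $\Xi$ and its covariant derivatives of size $O(\rho^{n+1}|\log\rho|)$. Theorems \ref{main} and \ref{sob} then give the following extension of Theorem \ref{LiWang}.

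\begin{corollary}\label{dom}
If some contact form on $\partial\Omega$ has nonnegative Webster scalar curvature, or equivalently if $Y(\partial\Omega)\ge0$, then the Cheng--Yau metric has spectrum $[n^2/2,\infty)$ and satisfies \eqref{sharp}.
\end{corollary}

Since the hypothesis is CR invariant, the corollary can also be used to compute the sign of $Y(\partial\Omega)$. Let $P\subset\mathbb C^n$ be the unit polydisc.

\begin{corollary}\label{convex}
There is $\delta>0$ such that every smoothly bounded strictly pseudoconvex domain with $(1-\delta)P\subset\Omega\subset P$ has $\lambda_0<n^2/2$ and $Y(\partial\Omega)<0$. In particular there are strictly convex domains whose boundaries carry no contact form of nonnegative Webster scalar curvature.
\end{corollary}

\begin{proof}
The complete K\"ahler--Einstein metric $\omega_P=\ddb u_P$ is a product of $n$ discs of Gauss curvature $-(n+1)$. Hence $\lambda_0(P)=n(n+1)/4<n^2/2$, and some $\psi\in C_c^\infty(P)$ has Rayleigh quotient below $n^2/2$.

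Let $(1-\delta_j)P\subset\Omega_j\subset P$ with $\delta_j\to0$, and let $\omega_j=\ddb u_j$ be the Cheng--Yau metrics. Yau's Schwarz lemma for volume forms \cite{Ya} gives $u_P\le u_j\le u_{(1-\delta_j)P}$ on $(1-\delta_j)P$. So $u_j\to u_P$ locally uniformly, and by \cite{BT} the currents $\omega_j^{n-1}$ and $\omega_j^n$ converge weakly to $\omega_P^{n-1}$ and $\omega_P^n$. The Rayleigh quotient of $\psi$ for $\omega_j$ is
\[
2n\,\frac{\int\sqrt{-1}\,\partial\psi\wedge\overline\partial\psi\wedge\omega_j^{n-1}}{\int\psi^2\omega_j^n},
\]
so it is below $n^2/2$ for large $j$. Corollary \ref{dom} then gives $Y(\partial\Omega_j)<0$. Finally, $P$ is exhausted by smooth strictly convex domains.
\end{proof}

Corollary \ref{convex} shows that the sign condition in Theorem \ref{main} cannot be omitted in any dimension $n\ge2$; an example for $n>2$ appears in \cite{LW}. Chanillo, Chiu and Yang \cite{CCY} asked whether the boundary of a strictly convex domain in $\mathbb C^2$ has positive Webster curvature, and Son \cite{So} gave a partial affirmative answer. By the corollary, the answer in general is negative for every choice of contact form.

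\end{document}
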